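\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{problem}{Problem}
\renewcommand{\theproblem}{\Alph{problem}}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Rea}{\mathbb R}
\newcommand{\Nat}{\mathbb N}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\rng}{\operatorname{Rng}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Rotund and smooth norms under Lipschitz isomorphisms]{On rotund and smooth renormings under Lipschitz isomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
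We prove that every Lipschitz-free space has an equivalent locally uniformly rotund norm. It follows that a locally uniformly rotund Banach space can be Lipschitz isomorphic to a space with no equivalent strictly convex norm. We also find two Lipschitz isomorphic spaces of continuous functions, one with an equivalent $C^\infty$-smooth norm and the other with no equivalent Fr\'echet smooth norm. This answers questions of Godefroy, Lancien and Zizler.
\end{abstract}

\maketitle

Every pointed metric space $M$ sits isometrically in its Lipschitz-free space $\F(M)$, the canonical predual of $\Lip_0(M)$. Since the work of G.~Godefroy and N.~Kalton \cite{GK03}, these spaces have been a basic tool for deciding which properties of a Banach space depend only on its metric. Reflexivity, the Radon--Nikod\'ym property, the Asplund property and the bounded approximation property are all preserved by Lipschitz isomorphisms, see \cite[Table 4]{GLZ14}. The isomorphism class is not. Nonseparable examples go back to I.~Aharoni and J.~Lindenstrauss \cite{AL78}, see also \cite{DGZ90,GK03}, and separable ones appeared recently in \cite{OAI26}.

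This paper is about the two central properties of renorming theory: having a locally uniformly rotund (LUR) norm and having a Fr\'echet smooth norm. The survey of G.~Godefroy, G.~Lancien and V.~Zizler lists both of the following questions as open \cite[Table 4]{GLZ14}.

\begin{problem}\label{prob:main}
Let $X$ and $Y$ be Lipschitz isomorphic Banach spaces.
\begin{enumerate}[label=(\roman*)]
\item If $X$ has an equivalent LUR norm, does $Y$ have one?
\item If $X$ has an equivalent Fr\'echet smooth norm, does $Y$ have one?
\end{enumerate}
\end{problem}

The survey also leaves (i) open when $Y$ is uniformly homeomorphic to $X$, and when $Y$ admits a Lipschitz or a coarse Lipschitz embedding into $X$ \cite[Tables 4 and 5]{GLZ14}. Separable spaces cannot give a counterexample to Problem~\ref{prob:main}. They always have LUR norms, and for them Fr\'echet smooth renormability is the same as the Asplund property.

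We answer all these questions in the negative, in ZFC. Our results are as follows:
\begin{itemize}
\item for every metric space $M$, the space $\F(M)$ has an equivalent LUR norm (see Theorem~\ref{thm:free});
\item every Banach space is a direct summand of a space which is Lipschitz isomorphic to a LUR space, with distortion as close to $1$ as we wish (see Corollary~\ref{cor:factor});
\item there are Lipschitz isomorphic spaces of continuous functions on trees such that the first has an equivalent $C^\infty$-smooth norm and an equivalent LUR norm, while the second has no equivalent norm which is Fr\'echet smooth or LUR (see Theorem~\ref{thm:smooth}).
\end{itemize}

As far as we know, LUR norms on nonseparable Lipschitz-free spaces were previously available only under extra assumptions on $M$. For instance, P.~H\'ajek and A.~Quilis \cite{HQ22} showed that $\F(X)$ has a projectional skeleton whenever the Banach space $X$ has one, and spaces with such a skeleton are LUR renormable \cite{Kub09}. Our proof uses no projections.

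It starts instead from an idea of L.~Candido, M.~C\'uth and B.~Vejnar \cite[Section 3]{CCV24}. They combine the theory of supports with a $\sigma$-discrete base of $M$, so that an element of $\F(M)$ can be examined on one basic open set at a time. Their goal is the $w^*$-separability of $\Lip_0(M)$. This calls for countably many linear functionals, which they produce when $M$ is complete, locally separable and of density at most continuum. A renorming only needs convex functions. We may therefore attach a single seminorm to each basic open set, however large that set is, and all restrictions on $M$ disappear.

The paper is organized as follows. Section~\ref{sec:troyanski} contains a version of S.~Troyanski's renorming argument in which seminorms replace projections. In Section~\ref{sec:free} we apply it to Lipschitz-free spaces and solve Problem~\ref{prob:main}(i). In Section~\ref{sec:trees} we solve Problem~\ref{prob:main}(ii) by constructing a Lipschitz right inverse for a quotient map of the kind studied by R.~Haydon \cite{Hay99}. Section~\ref{sec:final} lists some consequences and questions.

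All Banach spaces are real and $\Nat=\{1,2,\dots\}$. A norm $N$ is \emph{LUR} if $N(x_n-x)\to0$ whenever $N(x_n)=N(x)=1$ and $N(x_n+x)\to2$. Smoothness of a norm always means smoothness away from the origin. A \emph{Lipschitz isomorphism} is a bijection $h$ such that $h$ and $h^{-1}$ are Lipschitz, and its \emph{distortion} is $\Lip(h)\Lip(h^{-1})$. We write $\delta:M\to\F(M)$ for the canonical isometry. Background on renormings can be found in \cite{DGZ93}, and on Lipschitz-free spaces in \cite{GK03}.

\section{Troyanski's argument for seminorms}\label{sec:troyanski}

We shall obtain LUR norms from the following sufficient condition.

\begin{prop}\label{prop:criterion}
Let $(X,\|\cdot\|)$ be a Banach space, $(p_\gamma)_{\gamma\in\Gamma}$ a family of seminorms on $X$ and $(v_\gamma)_{\gamma\in\Gamma}$ a family of vectors in $X$. Assume that
\begin{enumerate}[label=(\alph*)]
\item\label{it:sum} there is $C>0$ with $\sum_{\gamma\in\Gamma}p_\gamma(x)^2\leq C\|x\|^2$ for all $x\in X$;
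\item\label{it:span} every $x\in X$ belongs to $\overline{\Span}\{v_\gamma\colon p_\gamma(x)>0\}$.
\end{enumerate}
Then for every $\eta>0$ there is a LUR norm $N$ on $X$ with $\|\cdot\|\leq N\leq(1+\eta)\|\cdot\|$.
\end{prop}

\begin{remark}
The method is that of Troyanski \cite{Tro71} and Zizler \cite{Ziz84}, see also \cite[Chapter VII]{DGZ93}. There the numbers $p_\gamma(x)$ come from a linear decomposition of the space. That convex functions can play the same role is a theme of the nonlinear transfer technique of A.~Molt\'o, J.~Orihuela, S.~Troyanski and M.~Valdivia \cite{MOTV09}. We claim no originality for Proposition~\ref{prop:criterion}, but we give a direct proof of the exact statement we need.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
We may assume that $X\neq\{0\}$ and, after rescaling the seminorms, that $C=1$. For $A\subset\Gamma$ put
\[
F_A(x):=\sum_{\gamma\in A}p_\gamma(x)^2.
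\]
If $A$ is finite and nonempty, let $E_A:=\Span\{v_\gamma\colon\gamma\in A\}$ and choose a nonempty finite set $\Phi_A\subset B_{X^*}$ such that
\begin{equation}\label{eq:norming}
\|v\|\leq2\max_{\varphi\in\Phi_A}|\varphi(v)|,\qquad v\in E_A.
\end{equation}
For such $A$ and for $m,l\in\Nat$ define
\begin{align*}
G_A(x)&:=\dist(x,E_A)^2+\frac1{|\Phi_A|}\sum_{\varphi\in\Phi_A}\varphi(x)^2,\\
H_{m,l}(x)&:=\sup\Big\{F_B(x)+\frac1lG_B(x)\colon B\subset\Gamma,\ 1\leq|B|\leq m\Big\}.
\end{align*}
Each of these functions is the square of a seminorm. Moreover $F_A\leq\|\cdot\|^2$, $G_A\leq2\|\cdot\|^2$ and $H_{m,l}\leq3\|\cdot\|^2$. Hence the formula
\[
N(x)^2:=\|x\|^2+\frac\eta2\Big(F_\Gamma(x)+\sum_{m,l\in\Nat}2^{-m-l}H_{m,l}(x)\Big)
\]
defines a norm with $\|\cdot\|\leq N\leq(1+\eta)\|\cdot\|$.

To see that $N$ is LUR, let $N(x_n)=N(x)=1$, put $y_n:=\frac12(x+x_n)$ and assume that $N(y_n)\to1$. Note that $x$, $x_n$ and $y_n$ lie in the unit ball of $\|\cdot\|$. For a convex function $Q$ on $X$ write
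\[
\Delta_n(Q):=\tfrac12\big(Q(x)+Q(x_n)\big)-Q(y_n)\geq0.
\]
This quantity is additive in $Q$ and $\Delta_n(N^2)\to0$. Consequently $\Delta_n(F_\Gamma)\to0$, and $\Delta_n(H_{m,l})\to0$ for all $m,l$. If $q$ is a seminorm, then
\begin{equation}\label{eq:delta}
\Delta_n(q^2)=\Big(\frac{q(x)-q(x_n)}2\Big)^2+\bigg[\Big(\frac{q(x)+q(x_n)}2\Big)^2-q(y_n)^2\bigg],
\end{equation}
and both summands are nonnegative. If $\varphi\in X^*$, then $\Delta_n(\varphi^2)=\frac14\varphi(x-x_n)^2$.

\medskip
\textbf{Step 1:} We show that $F_B(x_n)\to F_B(x)$ and $F_B(y_n)\to F_B(x)$, uniformly in $B\subset\Gamma$.

Put $P(z):=(p_\gamma(z))_{\gamma\in\Gamma}\in\ell_2(\Gamma)$ and $w_n:=\frac12(P(x)+P(x_n))$. Then $0\leq P(y_n)\leq w_n$ coordinatewise. We sum \eqref{eq:delta} over $q=p_\gamma$ and use that $(a-b)^2\leq a^2-b^2$ for $0\leq b\leq a$. This gives
\[
\tfrac14\|P(x)-P(x_n)\|_2^2+\|w_n-P(y_n)\|_2^2\leq\Delta_n(F_\Gamma)\to0.
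\]
So both $P(x_n)$ and $P(y_n)$ tend to $P(x)$ in $\ell_2(\Gamma)$. It remains to note that $|F_B(z)-F_B(x)|\leq2\|P(z)-P(x)\|_2$ whenever $\|z\|\leq1$.

\medskip
\textbf{Step 2:} Given $\varepsilon>0$, we find a nonempty finite $A\subset\Gamma$ with $\dist(x,E_A)<\varepsilon$ and $\Delta_n(G_A)\to0$.

By \ref{it:span} there is $t>0$ such that $A:=\{\gamma\colon p_\gamma(x)\geq t\}$ is nonempty and $\dist(x,E_A)<\varepsilon$. Since $P(x)\in\ell_2(\Gamma)$, the set $A$ is finite and
\[
g:=\min_{\gamma\in A}p_\gamma(x)^2-\sup_{\gamma\notin A}p_\gamma(x)^2>0,
\]
where $\sup\emptyset=0$. Let $m:=|A|$ and choose $l\in\Nat$ with $2/l\leq g/2$.

Suppose that $B\neq A$ and $|B|\leq m$. Then $A\setminus B\neq\emptyset$ and $|B\setminus A|\leq|A\setminus B|$, so $F_B(x)\leq F_A(x)-g$. By Step 1 there is $n_0$, independent of $B$, such that for $n\geq n_0$ and $z\in\{x,x_n,y_n\}$ we have $F_B(z)\leq F_A(z)-g/2$. As $\frac1lG_B(z)\leq g/2$, the supremum defining $H_{m,l}(z)$ is attained at $A$. Hence
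\[
\Delta_n(H_{m,l})=\Delta_n(F_A)+\tfrac1l\Delta_n(G_A),\qquad n\geq n_0,
\]
and therefore $\Delta_n(G_A)\to0$.

\medskip
\textbf{Step 3:} We conclude that $x_n\to x$.

Let $\varepsilon$ and $A$ be as in Step 2. From $\Delta_n(G_A)\to0$ we get $\dist(x_n,E_A)\to\dist(x,E_A)$, and also $\varphi(x_n-x)\to0$ for every $\varphi\in\Phi_A$. For large $n$ we may thus pick $u,u_n\in E_A$ with $\|x-u\|<\varepsilon$ and $\|x_n-u_n\|<\varepsilon$. By \eqref{eq:norming},
\[
\|x-x_n\|\leq2\varepsilon+2\max_{\varphi\in\Phi_A}|\varphi(u-u_n)|\leq6\varepsilon+2\max_{\varphi\in\Phi_A}|\varphi(x-x_n)|.
\]
So $\limsup_n\|x-x_n\|\leq6\varepsilon$, and $\varepsilon>0$ was arbitrary.
\end{proof}

\section{Lipschitz-free spaces}\label{sec:free}

Our first main result holds for metric spaces of any density.

\begin{thm}\label{thm:free}
For every pointed metric space $M$, the space $\F(M)$ admits an equivalent LUR norm. More precisely, for every equivalent norm $|\cdot|$ on $\F(M)$ and every $\eta>0$ there is a LUR norm $N$ with $|\cdot|\leq N\leq(1+\eta)|\cdot|$.
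\end{thm}

Together with the splitting of $\F(X)$ found by Godefroy and Kalton \cite{GK03}, it solves Problem~\ref{prob:main}(i).

\begin{cor}\label{cor:factor}
Let $X\neq\{0\}$ be a Banach space and let $\varepsilon>0$. There are a Banach space $W$, a LUR Banach space $Z$ with $\dens Z=\dens X$, and a Lipschitz isomorphism from $Z$ onto $W\oplus_1X$ of distortion at most $1+\varepsilon$.

In particular, there is a LUR Banach space of density continuum which is Lipschitz isomorphic to a Banach space admitting no equivalent strictly convex norm.
\end{cor}

\begin{remark}
A Lipschitz isomorphism is at once a uniform homeomorphism, a Lipschitz embedding and a coarse Lipschitz embedding. So Corollary~\ref{cor:factor} also settles the other three versions of Problem~\ref{prob:main}(i) from \cite{GLZ14}. The value $\varepsilon=0$ is not allowed, because by the Mazur--Ulam theorem a surjective isometry is affine and hence preserves strict convexity.
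\end{remark}

We turn to the proofs. For $K\subset M$ let $\F_M(K)$ be the closed linear span of $\delta(K)$ in $\F(M)$, with $\F_M(\emptyset)=\{0\}$. The theory of supports rests on the following intersection theorem of R.~Aliaga, E.~Perneck\'a, C.~Petitjean and A.~Proch\'azka.

\begin{fact}[{\cite[Theorem 2.1]{APPP20}}]\label{fact:intersection}
If $M$ is a complete pointed metric space and $(K_i)_{i\in I}$ is a family of closed subsets of $M$, then $\bigcap_{i\in I}\F_M(K_i)=\F_M\big(\bigcap_{i\in I}K_i\big)$.
\end{fact}

To an open set $U\subset M$ we attach the seminorm
\[
p_U(\mu):=\dist\big(\mu,\F_M(M\setminus U)\big),\qquad\mu\in\F(M).
\]
It measures how much of $\mu$ can be seen by Lipschitz functions living on $U$. The next two lemmas correspond to the two assumptions of Proposition~\ref{prop:criterion}.

\begin{lemma}\label{lem:disjoint}
If $\mathcal U$ is a family of pairwise disjoint open subsets of $M$, then $\sum_{U\in\mathcal U}p_U(\mu)\leq2\|\mu\|$ for every $\mu\in\F(M)$.
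\end{lemma}

\begin{proof}
We may assume that $\mathcal U$ is finite. By the Hahn--Banach theorem, for each $U\in\mathcal U$ there is a $1$-Lipschitz function $f_U\in\Lip_0(M)$ which vanishes on $M\setminus U$ and satisfies $\langle f_U,\mu\rangle=p_U(\mu)$. Put $f:=\sum_{U\in\mathcal U}f_U$. Given $x,y\in M$, at most two members of $\mathcal U$ meet $\{x,y\}$, so $|f(x)-f(y)|\leq2d(x,y)$. Thus $\sum_{U\in\mathcal U}p_U(\mu)=\langle f,\mu\rangle\leq2\|\mu\|$.
\end{proof}

\begin{lemma}\label{lem:recover}
Let $M$ be complete and let $\B$ be a base of $M$ consisting of nonempty open sets. For each $U\in\B$ fix a point $x_U\in U$. Then
\[
\mu\in\overline{\Span}\{\delta(x_U)\colon U\in\B,\ p_U(\mu)>0\}\qquad\text{for every }\mu\in\F(M).
\]
\end{lemma}

\begin{proof}
Put $S:=M\setminus\bigcup\{U\in\B\colon p_U(\mu)=0\}$. If $p_U(\mu)=0$, then $\mu\in\F_M(M\setminus U)$. So $\mu\in\F_M(S)$ by Fact~\ref{fact:intersection}.

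Let $x\in S$ and $r>0$. Choose $U\in\B$ which contains $x$ and lies in the open ball of radius $r$ around $x$. Then $p_U(\mu)>0$ by the definition of $S$, and $\|\delta(x)-\delta(x_U)\|<r$. Hence the closed span in the statement contains $\delta(S)$, and so it contains $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Passing to the completion of $M$ does not change $\F(M)$, so we assume that $M$ is complete. By \cite[Theorem 4.4.3]{Eng}, $M$ has a base $\B=\bigcup_{k\in\Nat}\B_k$ of nonempty open sets in which every $\B_k$ is a discrete family. In particular, the members of $\B_k$ are pairwise disjoint. Pick points $x_U\in U$, let $\Gamma:=\{(k,U)\colon k\in\Nat,\ U\in\B_k\}$, and put
\[
p_{(k,U)}:=2^{-k}p_U,\qquad v_{(k,U)}:=\delta(x_U).
\]
By Lemma~\ref{lem:disjoint},
\[
\sum_{\gamma\in\Gamma}p_\gamma(\mu)^2\leq\sum_{k\in\Nat}4^{-k}\Big(\sum_{U\in\B_k}p_U(\mu)\Big)^2\leq\frac43\|\mu\|^2.
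\]
So condition \ref{it:sum} of Proposition~\ref{prop:criterion} holds for every equivalent norm $|\cdot|$ on $\F(M)$. Condition \ref{it:span} is Lemma~\ref{lem:recover}. We conclude by applying the proposition to $(\F(M),|\cdot|)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
Let $\beta:\F(X)\to X$ be the bounded linear operator with $\beta\circ\delta=Id_X$. Choose $t\in(0,1)$ with $(1+t)^2/(1-t)\leq1+\varepsilon$. Equip $\F(X)$ with the equivalent norm $|\mu|:=t\|\mu\|+\|\beta\mu\|$, and let $W$ be $\ker\beta$ with the norm $t\|\cdot\|$. The map
\[
h:\F(X)\to W\oplus_1X,\qquad h(\mu):=\big(\mu-\delta(\beta\mu),\ \beta\mu\big),
\]
is a bijection with inverse $(w,x)\mapsto w+\delta(x)$. Given $\mu,\nu\in\F(X)$, write $x:=\beta\mu$ and $y:=\beta\nu$. Then
\[
\|h(\mu)-h(\nu)\|=t\big\|\mu-\nu-(\delta(x)-\delta(y))\big\|+\|x-y\|.
\]
This differs from $|\mu-\nu|$ by at most $t\|\delta(x)-\delta(y)\|=t\|x-y\|\leq t|\mu-\nu|$. So $h$ has distortion at most $(1+t)/(1-t)$ with respect to $|\cdot|$.

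Theorem~\ref{thm:free} gives a LUR norm $N$ with $|\cdot|\leq N\leq(1+t)|\cdot|$. The space $Z:=(\F(X),N)$ has the same density as $X$, and $h:Z\to W\oplus_1X$ has distortion at most $1+\varepsilon$.

For the last assertion take $X=\ell_\infty/c_0$. By a theorem of J.~Bourgain \cite{Bou80} this space has no equivalent strictly convex norm, so neither has $W\oplus_1X$.
\end{proof}

\section{Spaces of continuous functions on trees}\label{sec:trees}

Lipschitz-free spaces cannot be used for Problem~\ref{prob:main}(ii). Every nonseparable one contains $\ell_1(\omega_1)$ by \cite{HN17}, and so it is not Asplund. We keep the strategy of finding a good space with a bad quotient which splits in the Lipschitz sense, but we now work with trees.

\begin{thm}\label{thm:smooth}
There are trees $\Upsilon$ and $\Lambda$ of cardinality continuum such that
\begin{itemize}
\item $C_0(\Upsilon)$ and $C_0(\Lambda)$ are Lipschitz isomorphic;
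\item $C_0(\Upsilon)$ has an equivalent $C^\infty$-smooth norm and an equivalent LUR norm;
\item no equivalent norm on $C_0(\Lambda)$ is Fr\'echet smooth or LUR.
\end{itemize}
\end{thm}

It is a special case of a more general statement.

\begin{prop}\label{prop:tree}
Let $T$ be a tree which admits a strictly increasing function $\rho:T\to\Rea$. Then there is a tree $\Upsilon$ with underlying set $T\times(\Nat\cup\{0\})$ such that $C_0(\Upsilon)$ is Lipschitz isomorphic to $c_0(T\times\Nat)\oplus C_0(T)$, and $C_0(\Upsilon)$ has an equivalent $C^\infty$-smooth norm and an equivalent LUR norm.
\end{prop}

\begin{remark}
The tree $\Lambda$, Lemma~\ref{lem:bad} below and the device of enlarging a tree by inserting new nodes come from Haydon's paper \cite{Hay99}, where it is shown that Fr\'echet smooth renormability does not pass to quotients. What we add is a Lipschitz right inverse of the quotient map. Its formula treats positive and negative parts separately and takes suprema. The same device is used in the Lipschitz embeddings of $c_0$-sums into $\ell_\infty$ in \cite[Section 5]{Kal11} and \cite[Section 4]{CCV24}.
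\end{remark}

Let us fix the terminology. A \emph{tree} is a partially ordered set $T$ in which every set $(0,t]:=\{s\colon s\leq t\}$ is well ordered. We write $t^+$ for the set of immediate successors of $t$. A node is \emph{isolated} if it is minimal or has an immediate predecessor. As in \cite{Hay99}, trees are assumed to be Hausdorff, which means that two non-isolated nodes with the same strict predecessors are equal.

The intervals $[r,s]$ with $r$ isolated are compact and open, and form a base of a locally compact topology on $T$. Its isolated points are the isolated nodes. The space $C_0(T)$ of continuous functions vanishing at infinity is the closed linear span in $\ell_\infty(T)$ of the indicator functions $1_{(0,t]}$.

Let $\sigma:T\to\Rea$ be increasing, that is, $\sigma(s)\leq\sigma(t)$ for $s\leq t$. A node $t$ is \emph{bad} for $\sigma$ if there is a sequence of distinct nodes $u_j\in t^+$ with $\sigma(u_j)\to\sigma(t)$. A nonempty set $S\subset T$ is \emph{ever-branching} if every element of $S$ lies below two incomparable elements of $S$. We shall use Haydon's characterization.

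\begin{fact}[\cite{Hay99}]\label{fact:haydon}
For a tree $T$, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $C_0(T)$ has an equivalent LUR norm.
\item $C_0(T)$ has an equivalent Fr\'echet smooth norm.
\item $C_0(T)$ has an equivalent $C^\infty$-smooth norm.
\item There is an increasing function $\sigma:T\to\Rea$ which has no bad nodes and is not constant on any ever-branching set.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
For every $t\in T$ and $u\in t^+$ choose $m(u)\in\Nat$ with $\rho(u)-\rho(t)\geq1/m(u)$. On $\Upsilon:=T\times(\Nat\cup\{0\})$ we declare $(t,n)\preceq(s,k)$ if either
\begin{itemize}
\item $t=s$ and $n\leq k$, or
\item $t<s$ and $n\leq m(u)$, where $u$ is the unique element of $t^+$ with $u\leq s$.
\end{itemize}
In other words, we grow a chain $(t,0)\prec(t,1)\prec\cdots$ from each node $t$ and attach each $u\in t^+$ to this chain at height $m(u)$.

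The predecessors of any node are ordered lexicographically, so they are well ordered. The immediate successors of $(t,n)$ are $(t,n+1)$ and the nodes $(u,0)$ with $u\in t^+$ and $m(u)=n$. The non-isolated nodes are the nodes $(s,0)$ with $s$ non-isolated in $T$. It follows that $\Upsilon$ is a Hausdorff tree.

\medskip
\textbf{Step 1:} We check that $C_0(\Upsilon)$ has the required norms.

The function $\sigma(t,n):=\rho(t)$ is increasing on $\Upsilon$. The node $(t,0)$ has only one immediate successor. For $n\geq1$, the value of $\sigma$ is at least $\sigma(t,n)+1/n$ at every immediate successor of $(t,n)$ other than $(t,n+1)$. So there are no bad nodes.

Suppose that $\sigma$ is constant on $S$ and $(t,n)\in S$. Since $\rho$ is strictly increasing, all elements of $S$ above $(t,n)$ have first coordinate $t$, and so they form a chain. Thus $S$ is not ever-branching, and Fact~\ref{fact:haydon} applies.

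\medskip
\textbf{Step 2:} We define an operator $R:C_0(\Upsilon)\to C_0(T)$ with kernel $c_0(T\times\Nat)$.

Put $Rg(t):=g(t,0)$. This contraction sends the indicator function of $\{v\colon v\preceq(s,k)\}$ to $1_{(0,s]}$, so it maps $C_0(\Upsilon)$ into $C_0(T)$. All nodes in $T\times\Nat$ are isolated, whence $c_0(T\times\Nat)\subset\ker R$. Conversely, if $Rg=0$ and $\varepsilon>0$, then $\{|g|\geq\varepsilon\}$ is a compact set of isolated points, so it is finite. Therefore $\ker R=c_0(T\times\Nat)$.

\medskip
\textbf{Step 3:} We construct a Lipschitz right inverse of $R$.

For a nonnegative $f\in C_0(T)$ define $E_0f\in\ell_\infty(\Upsilon)$ by $E_0f(t,0):=f(t)$ and
\[
E_0f(t,n):=\min\Big\{f(t),\ \sup\{f(u)\colon u\in t^+,\ m(u)\geq n\}\Big\},\qquad n\in\Nat,
\]
with $\sup\emptyset=0$. Clearly $\|E_0f-E_0f'\|_\infty\leq\|f-f'\|_\infty$. We claim that $E_0f\in C_0(\Upsilon)$.

First let $f=1_A$ with $A$ compact and open. Write $A=\bigcup_{i=1}^q[r_i,s_i]$ with each $r_i$ isolated. Then $E_0f$ is the indicator function of
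\[
\widehat A:=(A\times\{0\})\cup\big\{(t,n)\in A\times\Nat\colon m(u)\geq n\text{ for some }u\in A\cap t^+\big\}.
\]
Consider the compact open set $J:=\bigcup_{i=1}^q[(r_i,0),(s_i,0)]\subset\Upsilon$. It consists of $A\times\{0\}$ and of the nodes $(t,n)$ for which there are $i$ and $u\in t^+$ with $r_i\leq t<u\leq s_i$ and $1\leq n\leq m(u)$. In particular $J\subset\widehat A$.

Now let $(t,n)\in\widehat A\setminus J$. Then $n\geq1$, and there are $i$ and $u\in[r_i,s_i]\cap t^+$ with $m(u)\geq n$. If $u>r_i$, then $t\geq r_i$ and so $(t,n)\in J$, which is false. Hence $u=r_i$, the node $t$ is the immediate predecessor of $r_i$, and $n\leq m(r_i)$. So $\widehat A\setminus J$ is a finite set of isolated nodes. It follows that $\widehat A$ is compact and open, and $E_01_A\in C_0(\Upsilon)$.

Next let $f\geq0$ be locally constant with compact support. Denote its nonzero values by $a_1<\dots<a_p$, and put $a_0:=0$ and $A_j:=\{f\geq a_j\}$. These sets are compact and open. As $f$ has finitely many values, the nonempty suprema in the definition of $E_0f$ are attained. Thus $\{E_0f\geq a_j\}=\widehat{A_j}$ for $1\leq j\leq p$, and
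\[
E_0f=\sum_{j=1}^p(a_j-a_{j-1})\,1_{\widehat{A_j}}\in C_0(\Upsilon).
\]
Such functions $f$ are dense in the positive cone of $C_0(T)$. Since $E_0$ is continuous and $C_0(\Upsilon)$ is closed in $\ell_\infty(\Upsilon)$, the claim follows.

For an arbitrary $f\in C_0(T)$ put
\[
Ef:=E_0(\max\{f,0\})-E_0(\max\{-f,0\}).
\]
Then $E:C_0(T)\to C_0(\Upsilon)$ is $2$-Lipschitz and $R\circ E=Id$. Therefore $g\mapsto(g-E(Rg),Rg)$ is a Lipschitz isomorphism of $C_0(\Upsilon)$ onto $\ker R\oplus C_0(T)$, with inverse $(w,f)\mapsto w+Ef$. In view of Step 2, this completes the proof.
\end{proof}

Let $\Lambda$ be the set of all injective maps $t:\alpha\to\Nat$, where $\alpha<\omega_1$ and $\Nat\setminus\rng t$ is infinite, ordered by extension. It is a Hausdorff tree of cardinality $2^\omega$. The immediate successors of $t$ are the maps $t^\frown n$ obtained by appending a value $n\notin\rng t$. For completeness we include a proof of the property of $\Lambda$ that we need.

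\begin{lemma}\label{lem:bad}
Every increasing function $\sigma:\Lambda\to\Rea$ has a bad node.
\end{lemma}

\begin{proof}
Replacing $\sigma$ by $\arctan\circ\,\sigma$ does not change the bad nodes, so we may assume that $\sigma$ is bounded. Let $t_0:=\emptyset$. Suppose that $t_j\in\Lambda$ and distinct numbers $n_1,\dots,n_j\notin\rng t_j$ have been chosen, and put
\[
\Lambda_j:=\{s\in\Lambda\colon s\geq t_j\text{ and }n_1,\dots,n_j\notin\rng s\}.
\]
Pick $t_{j+1}\in\Lambda_j$ with $\sigma(t_{j+1})>\sup\sigma(\Lambda_j)-2^{-j}$. Then pick $n_{j+1}\in\Nat$ outside $\rng t_{j+1}\cup\{n_1,\dots,n_j\}$.

The map $t:=\bigcup_jt_j$ is injective and omits every $n_j$, so $t\in\Lambda$. The nodes $u_j:=t^\frown n_{j+1}$ are distinct elements of $t^+$, and $u_j\in\Lambda_j$. Hence
\[
\sigma(t)\leq\sigma(u_j)<\sigma(t_{j+1})+2^{-j}\leq\sigma(t)+2^{-j},
\]
which shows that $t$ is bad.
\end{proof}

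\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
By Lemma~\ref{lem:bad} and Fact~\ref{fact:haydon}, no equivalent norm on $C_0(\Lambda)$ is Fr\'echet smooth or LUR. On the other hand, $\rho(t):=\sum_{n\in\rng t}2^{-n}$ is strictly increasing on $\Lambda$. So Proposition~\ref{prop:tree} gives a tree $\Upsilon$ of cardinality $2^\omega$ such that $C_0(\Upsilon)$ has the required norms and is Lipschitz isomorphic to $c_0(2^\omega)\oplus C_0(\Lambda)$.

It remains to absorb the first summand. The set $D$ of all $t\in\Lambda$ with domain $\omega+1$ is an antichain of isolated nodes and has cardinality $2^\omega$. It meets each interval $(0,t]$ in at most one point. Hence $f\mapsto f\cdot1_D$ is a bounded projection of $C_0(\Lambda)$ onto $c_0(D)$. Since $c_0(2^\omega)$ is isomorphic to its square, $c_0(2^\omega)\oplus C_0(\Lambda)$ is linearly isomorphic to $C_0(\Lambda)$.
\end{proof}

\section{Concluding remarks}\label{sec:final}

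Theorem~\ref{thm:free} has some further consequences for an arbitrary metric space $M$.
\begin{itemize}
\item The weak and norm topologies of $\F(M)$ generate the same Borel sets, because this is true in every LUR space \cite{Edg77}.
\item The space $\F(M)$ contains no isomorphic copy of $\ell_\infty$, since $\ell_\infty$ has no equivalent LUR norm \cite[Section II.7]{DGZ93}.
\item A Banach space $X$ with the lifting property of \cite{GK03} embeds linearly into $\F(X)$. So every such space has an equivalent LUR norm.
\item For every $\varepsilon>0$, the space $M$ embeds into a LUR Banach space with distortion at most $1+\varepsilon$.
\end{itemize}

We end with two comments on the scope of our examples.

\begin{remark}
LUR renormability is a three-space property \cite{GTWZ85}. So a Lipschitz split exact sequence whose kernel and quotient are both LUR renormable can never give a counterexample to Problem~\ref{prob:main}(i). This rules out the classical examples built from Johnson--Lindenstrauss spaces. In both of our constructions it is the middle space that has the good norm and the quotient that lacks it. We do not know whether the summand $W$ in Corollary~\ref{cor:factor} can be avoided, that is, whether every Banach space is Lipschitz isomorphic to a LUR space.
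\end{remark}

\begin{remark}
Passing to one-point compactifications in Theorem~\ref{thm:smooth} gives the same conclusions for two spaces $C(K)$ with $K$ scattered and compact. Indeed, both spaces in that theorem contain complemented copies of $c_0$, so adding the constants does not change their isomorphism classes. Our methods do not decide whether Lipschitz isomorphisms preserve the existence of a G\^ateaux smooth norm. Nor do they settle the case of weakly uniformly rotund norms, which is also listed in \cite[Table 4]{GLZ14}.
\end{remark}

\end{document}
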